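# Equisingular resolution with SNC fibers along the riso-stratification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Włodarczyk showed that a variety in characteristic zero has a resolution with SNC fibers which is equisingular over the strata of some stratification. We prove that, for quasi-projective varieties, the stratification can be fixed in advance. One can take the riso-stratification, which depends only on the metric geometry of the singularities. A single projective resolution, isomorphic over the smooth locus, has SNC fibers and is a simultaneous resolution along every riso-stratum.

In particular, complex algebraic families which are Lipschitz equisingular in the sense of Mostowski admit simultaneous resolutions, in every dimension.

## 0. Introduction

One would like a resolution of singularities to change only where the singularities change. Włodarczyk [Wł, §6] constructed a resolution $\sigma:\widetilde X\to X$ whose fibers have simple normal crossings (SNC), and a stratification of $X$ over whose strata the fibers form SNC families. His strata come from repeated use of generic smoothness on the output of Hironaka's algorithm. The construction gives no criterion, in terms of $X$ alone, for a given subvariety to lie in one stratum. The strata of [ENV] also depend on an algorithm, while the relative desingularization of [ATW] modifies the base.

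The problem of deducing simultaneous resolution from an equisingularity condition goes back to Zariski; see Teissier [Te] and Lipman [Li]. There are positive results for curves, for surfaces [La], for Zariski equisingular hypersurfaces by Jung's method [Vi], and for Newton non-degenerate families [LMS].

We give such a criterion for arbitrary singularities. Following Halupczok [Ha], consider the bijections of the set of arcs at a point $p$ which preserve $X$ and the leading term of the difference of any two arcs. They are called *risometries*. Bradley-Williams and Halupczok [BH] stratify $X$ by the number of directions in which a risometry can trivialize it at $p$. This is the *riso-stratification*.

Our main result, Theorem 6.1, is that the equisingular desingularization theorem of [Wł] holds with this stratification. Moreover the whole resolution, with its exceptional divisor, is smooth over any local retraction onto a stratum. Over $\mathbb C$, each connected stratum of a Lipschitz stratification [Mo] lies in a riso-stratum. Thus one resolution is simultaneous along all Lipschitz stratifications at once.

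The proof studies the orbits of the group of risometries. We cut them out by iterated Chow forms and show that they are open polydiscs. We then construct a modification of $X$ whose logarithmic formal fibers are the orbits. This forces it to be smooth and equisingular. We use Chow forms under torus actions as in [KSZ], and toric base change as in [AK] and [Tev].

The result has two limitations in comparison with [Wł]. We assume that $X$ is quasi-projective. Also, the stratification is canonical, but we do not prove that the resolution can be chosen functorially.

Section 1 states the results we quote. Section 2 treats risometries. Its first two lemmas and the definability of the orbits are essentially due to [Ha] and [BH], and we prove them in the form we need. Sections 3 and 4 give the equations and the analytic structure of the orbits. Section 5 constructs an orbifold model, and Section 6 proves the desingularization theorems.

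Throughout, $k$ is a field of characteristic zero. A variety is an integral separated $k$-scheme of finite type. Closed subvarieties may be reducible, and points of varieties are $\bar k$-points unless stated otherwise.

## 1. Formulation of the theorems used

Call a valued field $K\supset\bar k$ *admissible* if it is algebraically closed and spherically complete, $|\bar k^*|=1$, and $|K^*|=\mathbb R_{>0}$. An example is $\bar k((t^{\mathbb R}))$. We write $O$ for the valuation ring and $\kappa$ for the residue field. Every real valued extension of $K$ embeds in an admissible field. If $K\subset F\subset K'$ with $K,K'$ admissible, Kaplansky's theory gives an admissible field between $F$ and $K'$ whose residue field is algebraic over that of $F$.

We use the maximum norm on $K^N$. A *ball* is a set $B(x,r)=\{y:|y-x|<r\}$. For vectors, $a\approx b$ means that $|a-b|<|a|$ or $a=b=0$. The *direction* of $a\neq0$ is the line in $\kappa^N$ obtained by reducing $Ka$.

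A set is *semialgebraic* if it is a Boolean combination of conditions $|f|\le|g|$ with $f,g$ polynomials. We use Robinson's quantifier elimination for algebraically closed nontrivially valued fields. It says that a first-order formula defines a semialgebraic set, by the same conditions in all such fields. In particular first-order statements transfer between such fields over a common valued subfield.

**Definition 1.1.** A *coloring* $\chi$ of $K^N$ is given by two closed subvarieties, and $\chi(x)$ records which of them contain $x$. It has *degree* $\le e$ if both are cut out by polynomials of degree $\le e$.

A *risometry* is a bijection $g$ between subsets of $K^N$ such that $gx-gy\approx x-y$ for all $x,y$. Two colored balls are *risometric* if there is a color-preserving risometry between them.

Let $V\subset\kappa^N$ be a subspace, with a lift $\widetilde V\subset K^N$. A colored ball $B$ is *$V$-trivial* if there is a risometry $\varphi:B\to B$ such that $\chi\circ\varphi$ is constant on the cosets of $\widetilde V$ in $B$.

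The lift does not matter, since a matrix in $GL_N(O)$ reducing to the identity is a risometry. We need only the zero-dimensional part of the existence theorem for t-stratifications, in its uniform form.

**Theorem 1.2. Generic triviality** ([Ha, Theorem 1.1 and §4]). There is a bound $b(N,e)$ with the following property. For every coloring of $K^N$ of degree $\le e$, with $N\ge1$, there is a set $A$ of at most $b(N,e)$ points such that each ball disjoint from $A$ is $V$-trivial for some $V\ne0$.

The next three results concern Berkovich spaces over an admissible field. A semialgebraic set $T$ defines a subset $T^{an}\subset\mathbb A^{N,an}_K$.

**Theorem 1.3. Connected components** ([Du]). The set $T^{an}$ has finitely many connected components, and they are semialgebraic. In particular each contains a $K$-point.

**Theorem 1.4. Vanishing on polydiscs** ([Ba], [vdP]). On a closed polydisc, the sheaf of analytic functions of absolute value $<1$ has $H^1=0$.

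**Theorem 1.5. Formal fibers** ([Bo, §6]). Let $\mathcal Y$ be flat and finitely presented over $O$, with reduced equidimensional special fiber, and let $q$ be a closed point of that fiber. The formal fiber at $q$ is connected. It is an open unit polydisc if and only if $\mathcal Y$ is smooth at $q$.

Besides Hironaka's theorem, we use one more desingularization result.

**Theorem 1.6. Destackification** ([Be, Theorem 1.2]). Let $\mathcal X$ be a smooth Deligne–Mumford stack of finite type over $k$, with finite inertia, diagonalizable stabilizers and an ordered SNC divisor. There is a sequence of blow-ups of smooth centers having normal crossings with the boundary, and of root constructions along boundary components, after which the coarse space is smooth with SNC boundary. The sequence is functorial for smooth stabilizer-preserving morphisms.

## 2. Risometries and their orbits

In this section $K$ is admissible. A *complement* of $V\subset\kappa^N$ is a subspace $H\subset K^N$ whose reduction is complementary to $V$. Then $K^N=\widetilde V\oplus H$ isometrically. A *slice* of a ball is its intersection with a coset of $H$.

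**Lemma 2.1.**

1. A map $f$ between balls of the same radius with $fx-fy\approx x-y$ is bijective.
2. Let $B$ be $V$-trivial and let $H$ be a complement. Then $\varphi$ can be chosen to preserve the $\widetilde V$-coordinate and to be the identity on a given slice. Thus $B$ is risometric to the cylinder over that slice.
3. If two $V$-trivial balls are risometric, so are their slices parallel to $H$.
4. If $B(x,r')$ is $V$-trivial for all $r'<r$, then so is $B(x,r)$.

*Proof.* (1) Fix $c$ in the target and $x_0$ in the source. The map $x\mapsto x-f(x)+c$ strictly decreases distances and preserves the closed ball of radius $|f(x_0)-c|$ about $x_0$. It has a fixed point by spherical completeness.

(2) Write points as $(a,z)\in\widetilde V\oplus H$. By (1), $\psi(a,z)=(\mathrm{pr}_{\widetilde V}\varphi(a,z),z)$ is a risometry. Replacing $\varphi$ by $\varphi\psi^{-1}$ makes it preserve $a$. If it now induces $\varphi_0$ on the given slice, replace it by $\varphi\circ(\mathrm{id}\times\varphi_0^{-1})$.

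(3) Let $g:B\to B'$ be the risometry, and choose $\varphi'$ for $B'$ as in (2). Restrict $\mathrm{pr}_H\circ\varphi'^{-1}\circ g$ to a slice and apply (1).

(4) Take $r_i\uparrow r$. Choose $\varphi_i$ on $B(x,r_i)$ as in (2), for the slice through $x$. It fixes $x$, so it preserves all smaller balls about $x$. Define $\varphi(y)=\varphi_i(y)$ for the least $i$ with $y\in B(x,r_i)$. This is a risometry, and $\chi\circ\varphi$ is the cylinder over the slice. ∎

Conjugating a translation by $\varphi$ gives the following consequence of (2). For $\delta\in\widetilde V$ smaller than the radius of $B$, there is a color-preserving risometry $\alpha_\delta$ of $B$ which adds $\delta$ to the $\widetilde V$-coordinate and satisfies $\alpha_\delta x-x\approx\delta$. We call it a *shift along $V$*.

**Lemma 2.2.** For every colored ball $B$ there is a largest subspace $V(B)$ along which it is trivial. If $g$ is a color-preserving risometry of a ball and $\delta=gx-x\ne0$, then the direction of $\delta$ lies in $V(B(x,|\delta|))$.

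*Proof.* We first prove the second assertion for any maximal subspace $V$ along which $B=B(x,|\delta|)$ is trivial. Since $g^{i+1}x-g^ix\approx\delta$, we have $g^iB=B+i\delta$. These balls are disjoint because $\operatorname{char}\kappa=0$.

If the direction of $\delta$ is not in $V$, choose a complement $H$ containing $\delta$. The slices of the balls $g^iB$ by $x+H$ are disjoint, and they are risometric by Lemma 2.1(3). By Theorem 1.2 on $x+H$, one of them is trivial in a nonzero direction. Hence so is the slice of $B$. By Lemma 2.1(2), this contradicts the maximality of $V$.

Now let $B(x,r)$ be both $V$-trivial and $W$-trivial, and let $r'<r$. Apply what we proved to shifts of size $r'$ along $W$. Any maximal subspace containing $V$ along which $B(x,r')$ is trivial then contains $W$. By Lemma 2.1(4), $B(x,r)$ is $(V+W)$-trivial. ∎

Let $B,B'$ be colored balls of the same radius, with $x\in B$ and $x'\in B'$. Write $x\sim_0x'$ if the colors agree. Write $x\sim_{s+1}x'$ if for every $y\in B$ there is $y'\in B'$ with
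$$y'-x'\approx y-x,\qquad y\sim_sy',$$
and conversely. These are first-order equivalence relations, and $\sim_{s+1}$ implies $\sim_s$. They persist in smaller balls of equal radius about $x$ and $x'$. A color-preserving risometry taking $x$ to $x'$ gives $x\sim_sx'$ for all $s$.

**Proposition 2.3.** There is $s=s(N,e)$ such that, for colorings of degree $\le e$, the relation $x\sim_sx'$ implies the existence of a color-preserving risometry $B\to B'$ taking $x$ to $x'$.

*Proof.* We use induction on $N$, the case $N=0$ being clear. Put $s'=s(N-1,e)$ and $s=s'+2b(N,e)+2$.

**Step 1. Removing finitely many points.** Let $f:F\to F'$ be a risometry of nonempty finite sets, with $a\sim_{i+1}f(a)$ for all $a\in F$. Given $y\notin F$, choose a nearest point $a\in F$, and then $y'\sim_iy$ with $y'-f(a)\approx y-a$. By the ultrametric inequality, $y\mapsto y'$ extends $f$ to a risometry.

Start from $x\mapsto x'$ and repeat this in both directions. We may then assume that $F,F'$ contain the points of the sets of Theorem 1.2 lying in $B,B'$, and that $a\sim_{s'+2}f(a)$ for all $a$.

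The set $B\setminus F$ is the disjoint union of the balls $B(y,\operatorname{dist}(y,F))$. The conditions $y'-f(a)\approx y-a$, for $a\in F$, match them bijectively with the corresponding balls of $B'\setminus F'$. Arbitrary risometries between matched balls glue with $f$ to a risometry $B\to B'$.

It therefore suffices to show that $B$ and $B'$ are risometric when $x\sim_{s'+1}x'$ and both $V(B)$ and $V(B')$ are nonzero.

**Step 2. Slicing.** Let a hyperplane $H$ be a complement of lines $L\subset V(B)$ and $L'\subset V(B')$. If $x\sim_ix'$, the same relation holds in the slices through these points. Indeed, if $y$ is in the first slice, a shift along $L'$ of size $<|y-x|$ moves the corresponding $y'$ into the second slice, and we use induction on $i$.

For $i=s'$, the induction on $N$ gives a color-preserving risometry of the slices taking $x$ to $x'$.

**Step 3. A common direction.** Choose lines $L\subset V(B)$ and $L'\subset V(B')$. We claim that $L'\subset V(B)$. If $L'\ne L$, choose a complement $H$ of $L$ containing a lift of $L'$. Let $\delta\ne0$ be in this lift and smaller than the radius of $B$.

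Shift $x'$ by $\delta$ and use $x\sim_{s'+1}x'$. We get $y\in B$ with $y-x\approx\delta$ and $y\sim_{s'}x$. After a smaller shift along $L$, we may assume $y\in x+H$. Step 2, applied to two copies of $B$, gives a color-preserving risometry of the slice taking $x$ to $y$. It extends to $B$ by Lemma 2.1(2).

By Lemma 2.2, $L'\subset V(B(x,|\delta|))$. The claim follows from Lemma 2.1(4).

Now apply Step 2 with $L=L'$. Both balls are risometric to cylinders along $L'$ over risometric slices. ∎

From now on the coloring is given by closed $k$-subvarieties $Z\subset X\subset\mathbb A^N$. Let $G=G_K$ be the group of color-preserving risometries of $K^N$ which move every point by less than $1$. A color-preserving risometry of a ball of radius $\le1$, extended by the identity, belongs to $G$.

Fix $s$ as in Proposition 2.3, and compute $\sim_s$ in balls of radius $1$. Then
$$Gx=\{x'\in B(x,1):x'\sim_sx\}.\tag{2.1}$$
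Consequently an orbit $T=G_Kx$ is semialgebraic, and $T(K')=G_{K'}x$ for every admissible extension $K'$.

## 3. Chow forms and equations of the orbits

**Definition 3.1.** A *block* of exponent $l$ is a pair $(a,b)$ of vectors of polynomials over $k$, such that the $l$-th power of each entry of $a$ is an entry of $b$. We let $\mathbb G_m$ act on its values with weights $(1,l)$.

Two values are *equivalent*, written $(a,b)\simeq(a',b')$, if both vanish, or if
$$|a-a'|^l<|b|\quad\text{and}\quad|b-b'|<|b|.$$
A *block system* $h$ is a finite sequence of blocks. Equivalence of its values is defined block by block.

The class of $b$ under $\approx$ determines the class of $(a,b)$ up to finitely many possibilities.

**Lemma 3.2.** On any finite-dimensional representation of a split torus $\mathbb T$ there is a block system $H$ such that $H(C)\simeq H(C')$ if and only if $\lambda C\approx\lambda C'$ for all $\lambda\in\mathbb T(K)$.

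*Proof.* Decompose $C=\sum C_\alpha$ by weights. Choose $l$ clearing the denominators of the vertices of all the polytopes
$$\Big\{(t_\beta)\ge0:\ \sum t_\beta=1,\ \sum t_\beta\beta=\alpha\Big\}.$$
Let $b_\alpha$ be the component of weight $l\alpha$ of $C^{\otimes l}$. Take the blocks $(C_\alpha,b_\alpha)$.

Put $\rho_\alpha=|b_\alpha|^{1/l}$. Then $\log\rho_\alpha$ is the maximum of $\sum t_\beta\log|C_\beta|$ on the polytope. Linear programming duality gives
$$\rho_\alpha=\inf_\lambda|\lambda C|/|\lambda^\alpha|,$$
and the infimum is attained if it is nonzero.

If $H(C)\simeq H(C')$ and $\rho_\alpha\ne0$, then $|\lambda^\alpha(C_\alpha-C'_\alpha)|<|\lambda^\alpha|\rho_\alpha\le|\lambda C|$. The other components vanish. Hence $\lambda C\approx\lambda C'$.

Conversely, if this holds for all $\lambda$, then $C$ and $C'$ have the same numbers $\rho_\alpha$. For $\rho_\alpha\neq0$, choose $\lambda$ attaining the infimum. The relations $\lambda C\approx\lambda C'$ and $(\lambda C)^{\otimes l}\approx(\lambda C')^{\otimes l}$ give the two required inequalities. ∎

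Call a block system $h$ on $\mathbb A^N$ *locally invariant* if the following holds for all admissible $K\subset K'$ and every orbit $T$ over $K$. Whenever $x\in T(K)$ and $x'\in T(K')$ lie over the same connected component of $T^{an}$, we have $h(x)\simeq h(x')$.

**Proposition 3.3.** Let $h$ be locally invariant. Let $M\subset\mathbb A^N$ be a closed $k$-subvariety of pure dimension $d$, preserved by all the groups $G_K$. There is a locally invariant system $h^+$ with the following property. If $h^+(x)\simeq h^+(x')$, then for every $y\in M(K)$ there is $y'\in M(K)$ with
$$y'-x'\approx y-x,\qquad h(y')\simeq h(y).$$

*Proof.* **Step 1. The construction.** Let $\Gamma_x\subset\mathbb P$ be the projective closure of
$$\{(y-x,h(y)):y\in M\}.$$
It is a translate of $\Gamma_0$. Translating the Chow form of $\Gamma_0$ gives a Chow form $C(x)$ of $\Gamma_x$. It is polynomial in $x$, and $C(x')\approx C(x)$ when $|x-x'|<1$.

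Let $\mathbb T$ be the torus which scales $y-x$ and each block of $h$ separately. It acts on the space of Chow forms. Put $h^+=H\circ C$, with $H$ as in Lemma 3.2.

The reduction of the projective point $[\lambda C(x)]$ is the Chow point of a $d$-cycle. Its support $\Gamma_{x,\lambda}\subset\mathbb P(\kappa)$ is the set of reductions of the points $\lambda(y-x,h(y))$, for $y\in M(K)$. Such a reduction depends only on the classes of $y-x$ and $h(y)$. Here we use $|\mu||b|^{1/l}\le\max(1,|\mu^lb|)$ for $\mu\in K^*$.

**Step 2. Rationality of the reductions.** Let $x\in T(K)$, $x'\in T(K')$ and $\lambda\in\mathbb T(K)$. We show that every component $Q$ of $\Gamma_{x',\lambda}$ is defined over $\kappa$.

Choose an admissible $K''\supset K'$ and $y'\in M(K'')$ such that the reduction $q$ of $\lambda(y'-x',h(y'))$ is generic in $Q$ over $\kappa'$. Choose $g\in G_{K''}$ with $gx=x'$, and put $y=g^{-1}y'$.

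Since $y\in M$, there is an admissible field $K_1$ between $K(y)$ and $K''$ whose residue field $\kappa_1$ has transcendence degree $\le d$ over $\kappa$. Apply Theorem 1.3 and local invariance over $K_1$ to the orbit of $y$. We get $y_1\in K_1^N$ with $h(y')\simeq h(y_1)$. Also $y'-x'\approx y-x$. Hence $q\in\mathbb P(\kappa_1)$.

The Zariski closure of $q$ over $\kappa$ is therefore geometrically irreducible of dimension $\le d$. It contains $Q$, so it equals $Q$.

**Step 3. Local invariance.** By Step 2, the map $[\lambda C]$ sends $T^{an}$ into the union of the residue classes of $\kappa$-rational points. These classes are open and disjoint. So the reduction of $[\lambda C]$ is constant on each connected component.

If $x,x'$ lie over one component, there are thus scalars $c_\lambda$ with
$$\lambda C(x')\approx c_\lambda\,\lambda C(x).$$
For a fixed scalar, this is an open condition on the absolute values of the coordinates of $\lambda$. These range over a connected real orthant. Hence $c_\lambda\approx c_1\approx1$ for all $\lambda$. Lemma 3.2 gives $h^+(x')\simeq h^+(x)$.

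**Step 4. Finding $y'$.** Suppose $h^+(x)\simeq h^+(x')$. Then $\Gamma_{x,\lambda}=\Gamma_{x',\lambda}$ for all $\lambda$. Given $y$, regard $y-x$ as one more block. Scale each nonzero block of $(y-x,h(y))$ to have norm $1$, and let $q$ be the reduction. Let $z$ denote the coordinates of the blocks which vanish at $y$. Let $\Gamma'$ be the affine part of $\Gamma_{x'}$, scaled in the same way.

We are free to multiply the vanishing blocks by arbitrarily large scalars. Therefore $\Gamma'$ has points with reduction $q$ and with $|z|$ arbitrarily small.

Suppose it had none with reduction $q$ and $z=0$. Then some polynomial $f$ over $O$ would vanish on $\Gamma'\cap\{z=0\}$ and satisfy $\bar f(q)\ne0$. By the Nullstellensatz, a power of $f$ lies in the ideal $(z)$ on $\Gamma'$. This bounds $|z|$ away from zero at points with reduction $q$, a contradiction.

A point with reduction $q$ and $z=0$ gives the required $y'$. ∎

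**Theorem 3.4.** There is a locally invariant block system $h$ such that, over every admissible field,
$$\Omega(x):=\{x'\in B(x,1):h(x')\simeq h(x)\}\subset Gx.$$
If $X$ and $Z$ are cones, the entries of $h$ can be taken homogeneous.

*Proof.* Let $Z_d$ be the union of the $d$-dimensional components of $Z$, and define $X_d$ likewise. These sets are preserved by $G$. Indeed, $\dim_xZ$ is the dimension of the reduction of $c^{-1}(Z-x)\cap O^N$ for small $c$, and risometries preserve this reduction.

Apply Proposition 3.3 to the empty system and to each $X_d$ and $Z_d$. Let $h^0$ be the collection of the resulting blocks. Taking $y=x$ shows that $h^0(x)\simeq h^0(x')$ implies $x\sim_0x'$.

Put $h^{i+1}=(h^i)^+$, with $M=\mathbb A^N$. By induction, $|x-x'|<1$ and $h^i(x)\simeq h^i(x')$ imply $x\sim_ix'$. By (2.1) we can take $h=h^s$.

For cones, suppose that $h(cy)=\mu(c)h(y)$ for a cocharacter $\mu$ of the torus scaling the blocks. Then $C(cx)$ is $(c,\mu(c))\,C(x)$ times a fixed power of $c$. Thus $C_\alpha(x)$ is homogeneous, with degree an affine function of $\alpha$. So $b_\alpha$ is homogeneous of degree $l\deg C_\alpha$, and $h^+$ has the same property as $h$. ∎

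## 4. Analytic structure of the orbits

**Lemma 4.1.** Let $D$ be an open unit polydisc over an admissible field. Let $W\subset D\times\mathbb A^{1,an}$ be an open set whose geometric fibers over $D$ are all open discs of radius $1$. Then $W=\{|z-\phi|<1\}$ for an analytic function $\phi$ on $D$.

*Proof.* The fiber over $w\in D$ contains a point algebraic over the completed residue field of $w$. The mean of its conjugates lies in the same disc, since $\operatorname{char}\kappa=0$. Approximate this mean by a germ at $w$. Since $W$ is open, we obtain a local section.

The sections of $W$ thus form a torsor under the sheaf of Theorem 1.4. Hence there are sections $\phi_i=\sum a_{\nu,i}w^\nu$ over closed polydiscs $D_i$ of radii $s_i\uparrow1$.

We have $|a_{\nu,i+1}-a_{\nu,i}|<s_i^{-|\nu|}$. So for fixed $\nu$ the discs $B(a_{\nu,i},s_i^{-|\nu|})$ are nested, and they have a common point $a_\nu$. Put $\phi=\sum a_\nu w^\nu$. Then $\phi-\phi_{i+1}$ converges on $D_i$ and has norm $<1$ there. Thus $\phi$ is a section over $D$. ∎

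**Theorem 4.2. The orbits are polydiscs.** Let $T=Gx$. Then $T=\Omega(x)$, and $T^{an}$ is a locally closed analytic subspace isomorphic to an open unit polydisc.

Put $j=\dim V(B(x,1))$. The first $j$ coordinates of the polydisc can be taken to be $y_i-y_i(x)$, for linear forms $y_1,\dots,y_j$ over $k$.

*Proof.* **Step 1. Coordinates.** The spaces $V(r)=V(B(x,r))$, for $0<r\le1$, do not depend on $x\in T$. They increase as $r$ decreases. Let $d$ be their largest dimension. By Lemma 2.1(4) we may define
$$r_i=\max\{r\le1:\dim V(r)\ge i\},\qquad1\le i\le d.$$
Choose linear coordinates $y_1,\dots,y_N$ over $k$, and put $\pi_i=(y_1,\dots,y_i)$. For a general choice, $\pi_{\dim V(r)}$ is injective on $V(r)$ for every $r$.

By Lemma 2.2, a nonzero difference $\delta$ of points of $T$ has direction in $V(|\delta|)$. Hence
$$\pi_{i-1}\delta=0\ \Longrightarrow\ |\delta|\le r_i,\tag{4.1}$$
and $\pi_d$ is injective on $T$. These statements persist over all admissible extensions. Small shifts show that $\pi_d:T(K)\to K^d$ is open.

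**Step 2. An open immersion.** By Theorems 1.3 and 3.4, $T^{an}$ is a finite disjoint union of sets $\Omega(x_i)^{an}$, each a union of connected components. Each is open in the analytification of the variety defined by the blocks vanishing at $x_i$.

So $T^{an}$ is a reduced locally closed analytic subspace without boundary. By Step 1 it has pure dimension $d$, and $\pi_d$ is injective on its geometric points. Thus $\pi_d$ is finite of degree one near each point. Its target is normal, so it is an open immersion. In particular all the sets $W_i=\pi_i(T^{an})$, for $i\le d$, are open.

**Step 3. The fibers of $W_i\to W_{i-1}$.** Let $F$ be the fiber through $\pi_i(x')$, where $x'\in T(K)$. By (4.1), it lies in the closed disc of radius $r_i$ about $y_i(x')$. Shifts along $V(r_i)$ show that it contains the open disc.

Suppose it is larger. Then some $\delta=gx'-x'$ has $\pi_{i-1}\delta=0$ and $|y_i(\delta)|=|\delta|=r_i$. For each $m\ge1$ we have $g^mx'-x'\approx m\delta$. A shift of size $<r_i$ restores the first $i-1$ coordinates of $g^mx'$.

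So $F$ meets infinitely many residue discs of the closed disc. Being semialgebraic, it contains the Gauss point. This is impossible for an open subset of $\mathbb A^{1,an}$ contained in the closed disc.

Thus the fibers over $K$-points are open discs of radius $r_i$. This is a first-order statement, so it holds for all geometric fibers.

**Step 4. Conclusion.** By Lemma 4.1 and induction, each $W_i$ is isomorphic to an open unit polydisc. For $i\le j$ we have $r_i=1$, and we can use the coordinate $y_i-y_i(x)$. Finally $T^{an}\cong W_d$ is connected, so local invariance gives $T=\Omega(x)$. ∎

For $p\in\bar k^N$, put $V(p)=V(B(p,1))$. For a set $J$ of blocks, let $Y_J\subset\mathbb A^N$ be the reduced locally closed set on which exactly the blocks in $J$ vanish.

**Corollary 4.3.** Each $Y_J$ is smooth, and $T_pY_J=V(p)$ for $p\in Y_J$. The connected components of the $Y_J$ form a stratification satisfying the frontier condition. They are the connected components of the sets $\{p:\dim V(p)=j\}$.

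*Proof.* For $p\in Y_J$ we have $Gp=\Omega(p)=Y_J\cap B(p,1)$. This is a polydisc, so $Y_J$ is smooth at $p$. At each distance $r<1$ from $p$, the directions of its points fill $T_pY_J$. Lemmas 2.2 and 2.1(4) give $T_pY_J\subset V(p)$, and shifts give the opposite inclusion.

Orbits are connected and each lies in one $Y_J$. So $G$ preserves each connected component $S$ of $Y_J$, and by continuity also $\overline S$. If $p\in\overline S$, then $Gp\subset\overline S$. Hence the whole stratum through $p$ lies in $\overline S$. This is the frontier condition, and it implies the last assertion. ∎

**Definition 4.4.** The *riso-strata* of $(X,Z)$ are the connected components of the sets $\{p\in X:\dim V(p)=j\}$, as in [BH].

The strata are $G$-invariant, so adding them to the coloring would produce no further refinement.

The definition is local and independent of the embedding. On $B(p,1)$, an étale change of coordinates is a linear map composed with a risometry. If $g$ is a color-preserving risometry for $X\times0\subset\mathbb A^{N+m}$, then $y\mapsto\mathrm{pr}_1g(y,0)$ is one for $X$, by Lemma 2.1(1). So the orbits in $X$ do not change when we add coordinates.

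By Lemma 2.1(2), the strata of $X\times\mathbb A^1$ are the products of those of $X$ with $\mathbb A^1$. If $X$ is a variety, its open stratum is $\operatorname{Reg}(X)\setminus Z$.

## 5. The orbifold model

Let $X$ now be a quasi-projective variety and $Z\subsetneq X$ a closed subset. Put $U=\operatorname{Reg}(X)\setminus Z$.

For an SNC divisor $E$ on a smooth space $W$, we call a morphism $(W,E)\to Y$ *smooth* if $W$ and all intersections of components of $E$ are smooth over $Y$.

**Proposition 5.1.** There is a smooth Deligne–Mumford stack $\mathcal X\to X$, with finite diagonalizable inertia and coarse space projective over $X$, having the following properties.

1. It is an isomorphism over $U$, and $\mathcal E=\mathcal X\setminus U$ is an SNC divisor.
2. The preimage of each riso-stratum $S\ne U$ is open in a union of components of $\mathcal E$.
3. Let $p\in S$, and let $y_1,\dots,y_j$ be functions near $p$ whose differentials are independent on $T_pS$. Then $(y_1,\dots,y_j):(\mathcal X,\mathcal E)\to\mathbb A^j$ is smooth at all points over $p$.

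*Proof.* **Step 1. A toric base change.** Embed $X$ in $\mathbb P^{N-1}$. Apply Theorem 3.4 to the cones over the closures of $X$ and $Z$. The blocks $(a_i,b_i)$ which do not vanish identically on the cone over $X$ define ideals $\mathcal I_i=(b_i)$ on $X$, for $i=1,\dots,m$. By Corollary 4.3, their product has zero set $X\setminus U$.

Let $X_1$ be the blow-up of this product. Let $X_2\to X_1$ be a resolution which is an isomorphism over $U$ and has SNC boundary. The invertible ideals $\mathcal I_i\mathcal O_{X_1}$ define a morphism
$$X_1\to\mathcal A=[\mathbb A^m/\mathbb G_m^m].$$
Their orders of vanishing map each cone of the boundary of $X_2$ linearly to $\mathbb R_{\ge0}^m$.

Choose a regular projective subdivision of this orthant such that the image of each cone is a union of cones. We also require the coordinates to be totally ordered on each cone. Take the corresponding toric modification of $\mathcal A$, followed by a root of sufficiently divisible order along each toric divisor. Call the result $\mathcal A'$.

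Let $\mathcal X_i$ be the normalization of the closure of $U$ in $X_i\times_{\mathcal A}\mathcal A'$. We take $\mathcal X=\mathcal X_1$. It is finite over a root stack of a projective $X$-scheme. This gives the assertions on inertia and projectivity.

The morphism $\mathcal X_2\to\mathcal A'$ is toroidal. By our choices, each cone maps onto a cone, and each primitive ray generator maps to zero or to a primitive generator. Thus it is flat with reduced fibers, as in [AK, §§4–5].

We will prove that $\mathcal X_1\to\mathcal A'$ is smooth. This and (3) can be checked after the smooth base change to the punctured cone over $X$, which preserves the strata. So we now regard $X$ as an open subset of the affine variety of Sections 2–4, and write $n$ for its dimension.

Choose a smooth toric chart $A\cong\mathbb A^m\to\mathcal A'$, and put $Q_i=\mathcal X_i\times_{\mathcal A'}A$. Let $\tau_1,\dots,\tau_m$ be the monomials on $A$ giving the map to the original $\mathbb A^m$. Then $Q_1$ is the normalization of the closure $P$ of
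$$\{(x,\alpha,(b_i(x)/\tau_i(\alpha))_i):x\in U,\ \alpha\in\mathbb G_m^m\}$$
in the product of $X\times A$ with punctured affine spaces. The map $\nu:Q_2\to Q_1$ is proper and birational.

**Step 2. Smoothness over a curve.** Fix $\alpha_0\in A$. Define $\alpha:\mathbb A^1\to A$ by replacing the zero coordinates of $\alpha_0$ by $t$. A subscript $\alpha$ will denote base change along this map.

The scheme $Q_{2,\alpha}$ is flat over $\mathbb A^1$. It has reduced special fiber and is smooth elsewhere, so it is normal. Since $\alpha$ is a torus translate of a toric map, $Q_{2,\alpha}$ is toroidal. Hence it has rational singularities.

Let $Q_{2,\alpha}\to\mathcal Y\to Q_{1,\alpha}$ be the Stein factorization. Then $\mathcal Y$ is finite over $P_\alpha$ and isomorphic to it for $t\ne0$. Its special fiber $\mathcal Y_0$ is reduced, because $\mathcal O_{\mathcal Y}/t$ embeds in the direct image of $\mathcal O_{Q_{2,\alpha}}/t$.

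Extend scalars to the valuation ring of $K=\bar k((t^{\mathbb R}))$. A formal fiber of $P_\alpha$ is the subset of $U^{an}$ on which $x$ has a prescribed reduction and each $b_i(x)/\tau_i(\alpha(t))$ has a prescribed nonzero reduction. Thus it prescribes the class of each $b_i(x)$ under $\approx$.

By the remark after Definition 3.1, this formal fiber is a finite disjoint union of open sets $\Omega(x)^{an}$. By Theorem 4.2 these are polydiscs. The same formal fiber is a finite disjoint union of formal fibers of $\mathcal Y$, which are open and connected.

Hence every formal fiber of $\mathcal Y$ is one orbit. By Theorem 1.5, $\mathcal Y$ is smooth over $\mathbb A^1$.

**Step 3. Smoothness over $A$.** Both $Q_{2,\alpha}$ and $\mathcal Y$ have rational singularities. So the derived direct image of $\mathcal O_{Q_{2,\alpha}}$ on $\mathcal Y$ is $\mathcal O_{\mathcal Y}$. Restricting to $t=0$ and using the flatness of $Q_2\to A$, we get
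$$R\nu_*\mathcal O_{Q_2}\otimes^L_{\mathcal O_A}\bar k(\alpha_0)=\mathcal O_{\mathcal Y_0},$$
where the right side is regarded as a sheaf of algebras on $Q_1$.

By Nakayama's lemma, the higher direct images of $\mathcal O_{Q_2}$ vanish along the fiber over $\alpha_0$. Since $\nu_*\mathcal O_{Q_2}=\mathcal O_{Q_1}$, the local criterion of flatness shows that $Q_1\to A$ is flat there, with fiber $\mathcal Y_0$.

Thus $\mathcal X\to\mathcal A'$ is smooth. This proves (1), since $\mathcal E$ is the preimage of the toric boundary.

**Step 4. The strata.** Near one of its points, a stratum $S\ne U$ is the zero set of a sum of some of the $\mathcal I_i$. These ideals are locally totally ordered on $\mathcal X$, so the sum becomes invertible. This proves (2).

Let $q\in\mathcal Y_0$ lie over $p\in S$, and first take $j=\dim S$. By Theorem 4.2, there are linear forms $y_1,\dots,y_j$ which, up to constants, begin a system of polydisc coordinates on the formal fiber at $q$.

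Étale coordinates at $q$ give another such system. The change between the two systems and its inverse are given by power series over $O$, so its Jacobian matrix is invertible over $O$. Therefore $dy_1,\dots,dy_j$ are independent on $\mathcal Y_0$ at $q$. Equivalently, they are independent on the intersection $\mathcal E(q)$ of the boundary components through the image of $q$.

By (2), any function vanishing on $S$ vanishes on $\mathcal E(q)$. So the differential of a function along $\mathcal E(q)$ depends only on its differential on $T_pS$. We have just shown that this linear map on $T_p^*S$ is injective. This proves (3) for all choices of functions. ∎

## 6. Equisingular desingularization and simultaneous resolution

As in [Wł, §4], a morphism $D\to S$ is *SNC* if it is étale locally a projection $D_0\times S\to S$, where $D_0$ is a union of coordinate hyperplanes.

**Theorem 6.1. Equisingular desingularization along the riso-stratification.** Let $X$ be a quasi-projective variety over a field of characteristic zero, and let $Z\subsetneq X$ be a closed subset, possibly empty. Put $U=\operatorname{Reg}(X)\setminus Z$. There are a smooth variety $\widetilde X$ and a projective birational morphism $\sigma:\widetilde X\to X$ with the following properties.

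1. The morphism $\sigma$ is an isomorphism over $U$, and $E=\sigma^{-1}(X\setminus U)$ is an SNC divisor.
2. For each riso-stratum $S\ne U$ of $(X,Z)$, the set $\sigma^{-1}(S)$ is open in a union of components of $E$, and $\sigma^{-1}(S)_{\rm red}\to S$ is SNC. In particular all reduced fibers of $\sigma$ are SNC.
3. The dual complexes of the geometric fibers over any one riso-stratum are isomorphic.
4. Let $p\in S$, and let $y_1,\dots,y_j$ be functions near $p$ whose differentials are independent on $T_pS$. Then $(y_1,\dots,y_j)\circ\sigma:(\widetilde X,E)\to\mathbb A^j$ is smooth near $\sigma^{-1}(p)$.

*Proof.* Apply Theorem 1.6 to the pair $(\mathcal X,\mathcal E)$ of Proposition 5.1, and let $(\widetilde X,E)$ be the resulting coarse pair. Blow-ups induce projective morphisms of coarse spaces, and root constructions induce isomorphisms. So $\sigma$ is projective. By functoriality for $U\to\operatorname{Spec}k$, nothing changes over $U$. This gives (1).

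Consider a point of $\mathcal X$ over $p$, with stabilizer $\Gamma$. The functions $y_i$ are $\Gamma$-invariant. By Proposition 5.1(3), they extend to a system of semi-invariant coordinates which includes equations of $\mathcal E$.

So, up to étale stabilizer-preserving morphisms, $(\mathcal X,\mathcal E)$ is the product of a pair with $\mathbb A^j$, and the $y_i$ are the coordinates of the last factor. By functoriality, destackification preserves this product. This proves (4).

The first assertion of (2) follows from Proposition 5.1(2). For the second, apply (4) to functions restricting to étale coordinates on $S$.

Finally, all intersections of the components of $\sigma^{-1}(S)$ are smooth and proper over $S$. The connected components of their geometric fibers form finite étale covers of $S$, compatibly with the face maps. Since $S$ is connected, (3) follows. ∎

For $Z=\emptyset$ this is Włodarczyk's equisingular desingularization with the stratification prescribed. For $X$ smooth it is an embedded version, turning $Z$ into an SNC divisor equisingularly along its riso-strata.

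**Corollary 6.2. Simultaneous resolution.** Let $f:X\to Y$ be a morphism to a smooth variety. Suppose that $df_p(V(p))=T_{f(p)}Y$ for all $p\in X$. Then $f\circ\sigma:(\widetilde X,E)\to Y$ is smooth.

For every $y\in Y$, the morphism $\widetilde X_y\to(X_y)_{\rm red}$ is a projective resolution. It is an isomorphism over the dense open set $U_y$, and has SNC boundary $E_y$.

*Proof.* Apply Theorem 6.1(4) to étale coordinates on $Y$. Since $E_y$ is a divisor, $U_y$ is dense in $\widetilde X_y$, and hence in its image $X_y$. ∎

Over $\mathbb C$, the hypothesis follows from a classical one.

**Theorem 6.3. Simultaneous resolution of Lipschitz equisingular families.** Let $k=\mathbb C$, and let $f:X\to Y$ be a morphism to a smooth variety. Suppose that for every $p\in X$, each vector of $T_{f(p)}Y$ has the form $df_p(\xi(p))$. Here $\xi$ is a Lipschitz vector field near $p$, in an affine embedding, whose local flow preserves $X$ and $Z$. Then the conclusions of Corollary 6.2 hold.

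In particular they hold if, near each point, $(X,Z)$ has a Lipschitz stratification on whose strata $f$ is a submersion.

*Proof.* We show that $\xi(p)\in V(p)$. We may assume $\xi(p)\neq0$.

Let ${}^*\mathbb C$ be a nonprincipal ultrapower of $\mathbb C$ over $\mathbb N$, valued by its ring of bounded elements. If $L$ is a Lipschitz constant of $\xi$, Gronwall's inequality for the flow $\phi_\tau$ gives
$$\|(\phi_\tau x-\phi_\tau y)-(x-y)\|\le(e^{L|\tau|}-1)\,\|x-y\|$$
in the Euclidean norm.

For infinitesimal real $\tau$, the map $\phi_\tau$ is therefore a color-preserving risometry of the infinitesimal neighborhood of $p$. Moreover $\phi_\tau p-p\approx\tau\xi(p)$. So at each nonzero valuative distance $<1$ from $p$ there is a point $x\sim_sp$ such that $x-p$ has direction $\xi(p)$.

This is a first-order statement over the trivially valued field $\mathbb C$. It therefore holds in every admissible field. Proposition 2.3 and Lemmas 2.2 and 2.1(4) give $\xi(p)\in V(p)$, and Corollary 6.2 applies.

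For the last assertion, every vector tangent to a stratum of a Lipschitz stratification extends to a Lipschitz vector field whose flow preserves the strata [Mo]. ∎
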